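\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\PP{{\mathbb P}}
\newcommand\kk{{\bf k}}
\newcommand\ga{{\bf G}_a}
\newcommand\OO{{\cal O}}
\newcommand\HH{{\cal H}}
\newcommand\cX{{\cal X}}
\newcommand\cY{{\cal Y}}
\newcommand\cZ{{\cal Z}}
\newcommand\cJ{{\cal J}}
\newcommand\eps{\varepsilon}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\qed{\,\,{$\blacksquare$}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{const}{Construction}
\newtheorem{ques}{Question}
\newtheorem{quess}[ques]{Questions}

\begin{document}

\title{Frobenius representation type\\ of matrix invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
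\maketitle

\begin{abstract}
It has been expected that in characteristic $p$ the ring of invariants of a
reductive group has finite $F$-representation type, i.e.\ that its iterated
Frobenius direct images are built from finitely many modules. We show that
this fails, in every positive characteristic, for the invariants of $N$
matrices of size $n$ under simultaneous conjugation, as soon as $n\ge 23$,
$N\ge 3$ or $n\ge 35$, $N\ge 2$. These rings are factorial and strongly
$F$-regular.

The obstruction lies in the higher direct images of the Frobenius morphism of
the quotient stack, which detect strata with unipotent stabilizers. The same
argument gives a smooth projective moduli space of quiver representations
with infinitely many Frobenius summands.
\end{abstract}

\section*{Introduction}

This paper concerns the Frobenius morphism in invariant theory. Let $R$ be a
finitely generated commutative algebra over an algebraically closed field
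$\kk$ of characteristic $p>0$. Denote by $F^e_*R$ the ring $R$ regarded as a
module over itself through $p^e$-th powers. The ranks of these modules grow
exponentially, but it may happen that all of them are assembled from a finite
list of modules. Smith and Van den Bergh \cite{sv} introduced this property
under the name of {\em finite $F$-representation type} (FFRT). They proved it
for the invariants of linearly reductive groups, and deduced that the rings of
differential operators on such quotients are simple.

The only connected linearly reductive groups in characteristic $p$ are tori,
and the problem is what happens for other reductive groups. Raedschelders,
\v{S}penko and Van den Bergh \cite{rsv1,rsv2} proved FFRT for the Pl\"ucker
ring of $Gr(2,n)$, a ring of $SL_2$-invariants, when $p\ge\max(n-2,3)$; see
\cite{ly} for recent work on the multiplicities. The expectation that all
rings of invariants of reductive groups have FFRT is recorded in \cite{rsv2}.
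Some restriction is needed, because Hashimoto and Singh \cite{hs} found a
modular representation of a finite group, over the algebraic closure of
${\mathbb F}_3(t)$, whose invariants do not have FFRT. This leaves open the
case of main interest, in which the group is connected, the representation is
defined over $\Z$, and $p$ is as large as we please. It turns out that the
answer is negative for one of the classical examples.

\begin{thm}\label{main}
Let $n\ge 23$ and $(N-1)(n-1)\ge 34$. Then for every prime $p$ the ring
$$R_{n,N}:=\kk[\Mat_n^{\oplus N}]^{GL_n}$$
of invariants of $N$ matrices under simultaneous conjugation does not have
finite $F$-representation type.
\end{thm}

In other respects the rings $R_{n,N}$ behave very well. They are factorial,
and the polynomial ring $\kk[\Mat_n^{\oplus N}]$ has a good filtration (see
\cite{do}), so they are strongly $F$-regular by Hashimoto's theorem
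\cite{ha}. Outside invariant theory, strongly $F$-regular rings without FFRT
were known from \cite{ss,tt}.

In Section 1 we pass from the quotient variety to the quotient stack. The
Frobenius morphism of a stack has higher direct images, given by the
cohomology of Frobenius kernels, and FFRT implies a finiteness property of
these sheaves in a range of degrees. The cohomology of Frobenius kernels was
used in \cite{rsv1,rsv2} to compute Frobenius summands.

Section 2 contains the main step. A cohomology class supported on a closed
substack comes from a finite thickening of it. Hence it can be multiplied by
$p^s$-th powers of functions on the substack, with $s$ fixed, even when these
functions do not extend to invariants. In this way the Frobenius direct
images of a stratum with stabilizer $\ga$ are split off from those of the
ambient stack.

In Section 3 we find such a stratum among the representations of a quiver.
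Its ring of functions is that of a trinomial hypersurface. In Section 4 we
deduce Theorem \ref{main} and its projective counterpart. The Appendix shows
that the hypersurface does not have FFRT.

\subsection*{Conventions}

By a stack we mean a quotient $[W/G]$ of a scheme of finite type over $\kk$ by
a smooth affine group. We use flat base change for such stacks, and the fact
that the cohomology of quasi-coherent sheaves on them commutes with filtered
colimits (see \cite{st}). The letter $F$ denotes the absolute Frobenius
morphism, $q=p^e$, and $G_e$ is the $e$-th Frobenius kernel of $G$. As usual,
$\alpha_p$ is the first Frobenius kernel of $\ga$. Each space
$H^i(\alpha_p,\kk)$ is one-dimensional.

\subsection*{Finite representation type}

It is convenient to have one definition for affine and projective schemes.

\begin{dfn}
A scheme $X$ of finite type over $\kk$ has {\em FFRT} if there are coherent
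sheaves $M_1,\dots,M_l$ on $X$ such that every $F^e_*\OO_X$ is a direct sum
of copies of them.
\end{dfn}

For $X=\Spec R$ this is the usual condition on the ring $R$. The graded
condition of \cite{sv} implies it, by forgetting the grading. For projective
$X$ it is the global FFRT of \cite{har}. Clearly it passes to open
subschemes.

\section{The Frobenius morphism of a stack}

\subsection{Higher direct images}\label{local}

For a stack $\cX=[W/G]$ we put
$$\HH^i_e(\cX):=R^iF^e_*\OO_\cX .$$
The base change of $F^e:\cX\to\cX$ along $W\to\cX$ is the morphism
$[W/G_e]\to W$ induced by the Frobenius morphism of $W$. The group $G_e$ is
infinitesimal and preserves every open subset of $W$. So the sections of
$\HH^i_e(\cX)$ over an affine open $\Spec A\subset W$ are
$$H^i(G_e,A),\qquad\mbox{with $g\in A$ acting as multiplication by $g^q$.}$$
The standard complex computing this cohomology consists of finitely generated
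$A$-modules. Thus $\HH^i_e(\cX)$ is coherent.

\begin{dfn}
A stack $\cX$ is {\em $F$-bounded in degree $i$} if there is a coherent sheaf
$M$ on $\cX$ such that every $\HH^i_e(\cX)$, $e\ge 0$, is a direct summand of
a finite sum of copies of $M$.
\end{dfn}

\subsection{\'Etale maps and retracts}

\begin{lemma}\label{pass}
Let $\cX$ be $F$-bounded in degree $i$. Then so is $\cY$ in each of the
following cases:
\begin{itemize}
\item there is a representable \'etale morphism $f:\cY\to\cX$, e.g.\ an open
embedding,
\item there are morphisms $f:\cY\to\cX$ and $r:\cX\to\cY$ with
$r\circ f\simeq id$.
\end{itemize}
\end{lemma}

{\it Proof:} Every morphism $f:\cY\to\cX$ commutes with $F$. Hence it gives a
base change map $f^*\HH^i_e(\cX)\to\HH^i_e(\cY)$, and these maps are
compatible with composition. If $f$ is representable and \'etale, then the
square formed by $f$ and $F^e$ is cartesian, and the map is an isomorphism by
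flat base change. In the second case the composition
$$\HH^i_e(\cY)=f^*r^*\HH^i_e(\cY)\to f^*\HH^i_e(\cX)\to\HH^i_e(\cY)$$
is the identity. In both cases we can take the sheaf $f^*M$ for $\cY$. \qed

\subsection{Large open subschemes}

\begin{prop}\label{large}
Let $\cX$ be a smooth stack and $j:X\hookrightarrow\cX$ an open substack which
is a scheme. Assume that the complement of $X$ has codimension at least $c$.
If $X$ has FFRT, then $\cX$ is $F$-bounded in all degrees $i\le c-2$.
\end{prop}

{\it Proof:} Since $\cX$ is smooth, the local cohomology sheaves of $\OO_\cX$
along the complement of $X$ vanish in degrees less than $c$. So the cone of
$\OO_\cX\to Rj_*\OO_X$ lies in degrees $\ge c-1$, and this remains true after
applying $RF^e_*$. We have $F^e\circ j=j\circ F^e$, and the Frobenius
morphism of the scheme $X$ is affine. Therefore
$$\HH^i_e(\cX)\simeq R^ij_*(F^e_*\OO_X),\qquad i\le c-2 .$$
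Let $M_1,\dots,M_l$ be as in the definition of FFRT. We may assume that each
of them occurs in some $F^e_*\OO_X$. Then each $R^ij_*M_a$ is a direct summand
of some $\HH^i_e(\cX)$, hence is coherent. We take
$M=\bigoplus_aR^ij_*M_a$. \qed

\section{Classes with supports}

\subsection{Multiplication by functions on the support}

Let $\cZ$ be a closed substack of $\cY=[W/G]$. The Leray spectral sequence of
$F^e$ has an edge map $H^i(\cY,\OO)\to\Gamma(\cY,\HH^i_e(\cY))$. Thus every
class in $H^i(\cY,\OO)$ gives a section of the restriction
$\HH^i_e(\cY)|_\cZ$, for every $e$.

\begin{const}\label{theta}
Assume that $\beta\in H^i(\cY,\OO)$ vanishes on $\cY\setminus\cZ$. We
construct an integer $s\ge1$ and an additive map
$$\theta:\Gamma(\cZ,\OO)\to H^i(\cY,\OO),\qquad\theta(1)=\beta,$$
with the following property. For $e\ge s$ let $\theta_e(f)$ be the section of
$\HH^i_e(\cY)|_\cZ$ given by $\theta(f)$. Then
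\begin{equation}\label{lin}
\theta_e\bigl(g^{p^{e-s}}f\bigr)=g\cdot\theta_e(f)
\qquad\mbox{for all } f,g\in\Gamma(\cZ,\OO).
\end{equation}
\end{const}

Let $I$ be the ideal of $\cZ$. By assumption $\beta$ comes from the
cohomology with supports, and
$$H^i_\cZ(\cY,\OO)=\varinjlim_m\Ext^i_\cY(\OO/I^m,\OO).$$
Indeed, the corresponding formula for sheaves holds on the noetherian scheme
$W$. It globalizes by the local-to-global spectral sequences, because
cohomology commutes with filtered colimits. The Frobenius powers $I^{[p^s]}$
are cofinal with the ordinary powers. So for some $s\ge1$ the class $\beta$
factors in the derived category of $\cY$ as
$$\OO\longrightarrow\OO/I^{[p^s]}
\stackrel{\widetilde\beta}{\longrightarrow}\OO[i].$$

Let $f\in\Gamma(\cZ,\OO)$ and let $\tilde f$ be a local lift of $f$ to $\OO$.
The element $\tilde f^{p^s}$ modulo $I^{[p^s]}$ does not depend on the lift.
Hence it is a global section of $\OO/I^{[p^s]}$, additive in $f$. We define
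$\theta(f)$ as the composition
$$\OO\stackrel{\tilde f^{p^s}}{\longrightarrow}\OO/I^{[p^s]}
\stackrel{\widetilde\beta}{\longrightarrow}\OO[i].$$

Formula (\ref{lin}) can be checked over an affine open $\Spec A\subset W$.
There the section of $\HH^i_e(\cY)$ given by $\theta(f)$ is the element of
$H^i(G_e,A)$ obtained by pulling back this composition along the flat morphism
$[\Spec A/G_e]\to\cY$. Choose lifts $\tilde f,\tilde g\in A$. When $f$ is
replaced by $g^{p^{e-s}}f$, the first arrow is multiplied by $\tilde g^{\,q}$.
This function is $G_e$-invariant, so the class in $H^i(G_e,A)$ is multiplied
by $\tilde g^{\,q}$ as well. By \ref{local} this is the action of $\tilde g$
on $\HH^i_e(\cY)$. After restriction to $\cZ$ it becomes the action of $g$,
which proves (\ref{lin}).

Notice that $s$ does not depend on $e$.

\subsection{Strata with additive stabilizer}

Let $P$ be a finitely generated normal domain over $\kk$. We assume that $P$
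is {\em $F$-split}, i.e.\ that the map $P\to F_*P$, $f\mapsto f^p$, has a
$P$-linear left inverse. Let $Y\subset\Spec P$ be a smooth open subset whose
complement has codimension at least two, so that $\Gamma(Y,\OO)=P$.

\begin{prop}\label{stratum}
Suppose that a stack $\cY$ contains $\cZ=Y\times B\ga$ as a closed substack,
and that there is a class $\beta\in H^i(\cY,\OO)$ such that
\begin{itemize}
\item $\beta$ vanishes on $\cY\setminus\cZ$,
\item the pullback of $\beta$ to $Y\times B\alpha_p$ comes from a non-zero
element $\beta_0\in H^i(\alpha_p,\kk)$.
\end{itemize}
If $\cY$ is $F$-bounded in degree $i$, then there is a finitely generated
$P$-module $L$ such that every $F^e_*P$ is a direct summand of a finite sum of
copies of $L$.
\end{prop}

{\it Proof:} Let $\iota:Y\to\cZ\subset\cY$ be given by the base point of
$B\ga$. For a coherent sheaf $E$ on $\cY$ put
$$\Phi(E):=\Gamma\bigl(Y,(\iota^*E)^{\vee\vee}\bigr).$$
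A reflexive sheaf on $Y$ extends to a reflexive sheaf on $\Spec P$ with the
same sections. So $\Phi$ is an additive functor to finitely generated
$P$-modules. Take $s$ and $\theta$ from Construction \ref{theta}. It suffices
to show that $F^{e-s}_*P$ is a direct summand of $\Phi(\HH^i_e(\cY))$ for all
$e\ge s$, for then $L=\Phi(M)$ has the required property.

By (\ref{lin}), the map $f\mapsto\iota^*\theta_e(f)$ gives a $P$-linear map
$$\sigma_e:F^{e-s}_*P\to\Phi(\HH^i_e(\cY)).$$

We now define a map out of $\Phi(\HH^i_e(\cY))$. Let
$u:Y\times B\alpha_p\to\cY$ be the natural morphism and $pr$ the projection
to $Y$. The Frobenius homomorphism of $\alpha_p$ is trivial, so the Frobenius
morphism of $B\alpha_p$ factors through the base point. Hence for $e\ge1$
$$F^e\circ u\simeq u\circ F^e\simeq\iota\circ F^e\circ pr .$$
This commutative square gives a base change map
$$\iota^*\HH^i_e(\cY)\to F^e_*R^ipr_*\OO
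=F^e_*\bigl(\OO_Y\otimes H^i(\alpha_p,\kk)\bigr)\simeq F^e_*\OO_Y,$$
where we use $\beta_0$ as a basis of $H^i(\alpha_p,\kk)$. The target is
locally free because $Y$ is smooth. So we obtain a $P$-linear map
$$\rho_e:\Phi(\HH^i_e(\cY))\to F^e_*P .$$

The element $\rho_e\sigma_e(f)\in P$ is the image of $u^*\theta(f)$ in
$\Gamma(Y,R^ipr_*\OO)=P$. In particular it does not depend on $e$, and it
equals $1$ for $f=1$. For $e=s$ the composition $\rho_s\sigma_s$ is a
$P$-linear map $P\to F^s_*P$ sending $1$ to $1$. Therefore
$$\rho_e\sigma_e(f)=f^{p^s}\qquad\mbox{for all }e\ge s .$$
In other words, $\rho_e\sigma_e$ is obtained by applying $F^{e-s}_*$ to the
iterated Frobenius map $P\to F^s_*P$. The latter has a left inverse since $P$
is $F$-split. Hence $\sigma_e$ has a left inverse. \qed

\section{A quiver}

We now produce data as in Proposition \ref{stratum} for the ring
\begin{equation}\label{P}
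P:=\kk[x_{a,j}]_{1\le a\le 3,\,1\le j\le 5}/(u_1+u_2+u_3),\qquad
u_a:=\prod_{j=1}^5x_{a,j}.
\end{equation}
The class $\beta$ will be a power of a class of degree two. As in the
localization theorem for equivariant cohomology (see \cite{qu}), a high power
vanishes where the action is free.

\subsection{A vector and a covector}

Let $\cJ$ be the stack of triples $(E,w,b)$, where $E$ is a vector bundle of
rank two, $w$ is a nowhere vanishing section of $E$, and $b$ is a nowhere
vanishing section of $E^*$. It carries the function $\tau=b(w)$.

Locally one can choose $w'$ such that $b(w')=1$ and $(w,w')$ is a basis. The
kernel of $b$ is spanned by $w-\tau w'$, so the other choices are
$w'+t(w-\tau w')$ with $1-\tau t$ invertible. Thus $\cJ$ is the classifying
stack of the group scheme $J=\Spec\kk[\tau,t,(1-\tau t)^{-1}]$ over the
$\tau$-line, with the group law
$$t_1*t_2=t_1+t_2-\tau t_1t_2 .$$
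The fibre of $\cJ$ at $\tau=0$ is $B\ga$.

\begin{lemma}\label{xi}
There is a class $\xi\in H^2(\cJ,\OO)$ such that $\tau^{p-1}\xi=0$, and the
pullback of $\xi$ to $B\alpha_p$ at $\tau=0$ is not nilpotent.
\end{lemma}

{\it Proof:} We use a familiar deformation of the Witt cocycle (cf.\
\cite{we}). Over $\Q$ the series
$-\tau^{-1}\log(1-\tau t)=\sum_{j\ge1}\tau^{j-1}t^j/j$ is additive for the
law $*$. Its truncation $\ell(t)=\sum_{j=1}^{p-1}\tau^{j-1}t^j/j$ has
coefficients in $\Z_{(p)}$. Comparing the two modulo $\tau^p$, we get
$$\ell(t_1)+\ell(t_2)-\ell(t_1*t_2)=\tau^{p-1}C(t_1,t_2),$$
where $C\in\Z_{(p)}[\tau,t_1,t_2]$ and
$$C|_{\tau=0}=\frac{(t_1+t_2)^p-t_1^p-t_2^p}{p}.$$
Modulo $p$ the polynomial $C$ is a $2$-cocycle of $J$, because $\tau^{p-1}C$
is a coboundary and $\tau$ is not a zero divisor. Let $\xi$ be its class. At
$\tau=0$ we have the Witt cocycle, whose class generates the even part of
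$H^\bullet(\alpha_p,\kk)$, a polynomial ring (see \cite{ja}, Part I,
Chapter 4). \qed

\subsection{Representations}\label{quiver}

Take two vertices $o,o'$ and join $o$ to $o'$ by three directed paths of
length four, disjoint except at the ends. We obtain $11$ vertices and $12$
arrows. These arrows will be called {\em edges}. They are labelled by pairs
$(a,j)$, where $1\le a\le3$ is the number of the path and $1\le j\le4$. The
underlying graph stays connected when one edge is removed.

Add one more vertex $*$, an arrow from $*$ to each of the $11$ vertices, and
an arrow from $o$ to $*$. We consider representations of this quiver of
dimension one at $*$ and of dimension two at all other vertices, with the
space at $*$ fixed to be $\kk$. Such a representation consists of planes $E_i$
with vectors $w_i\in E_i$, a covector $b\in E_o^*$, and a linear map $v_{a,j}$
for each edge. These data form the stack
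$$[V/H],\qquad H=GL_2^{11},\qquad\dim V=22+2+48=72 .$$
It has dimension $72-44=28$.

Let $\cY\subset[V/H]$ be the open substack where all $w_i$ and $b$ are
non-zero and at most one of the maps $v_{a,j}$ is not invertible. The triple
$(E_o,w_o,b)$ defines a morphism $\cY\to\cJ$. We denote the pullbacks of
$\tau$ and $\xi$ by the same letters.

By a {\em null endomorphism} of a representation we mean a collection
$\phi_i\in\End(E_i)$ which commutes with the edges and satisfies
$\phi_iw_i=0$, $b\phi_o=0$. Equivalently, it is an endomorphism vanishing at
$*$. Let $\cZ\subset\cY$ be the substack of families which admit a null
endomorphism with
$$\phi_o=w_o\otimes b .$$
The stack $\cY$ is covered by open substacks on which the edges of a fixed
spanning tree are invertible. On such a substack all the $\phi_i$ are
determined from $\phi_o$ by conjugation along the tree, and the remaining
conditions are equations. Hence $\phi$ is unique, and $\cZ$ is a closed
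substack.

\subsection{The closed stratum}

Let $Y\subset\Spec P$ be the open set where at most one of the twelve
coordinates $x_{a,j}$ with $j\le4$ vanishes. On $Y$ at least two of the
coordinates $x_{a,5}$ enter the equation with non-zero coefficients, so $Y$ is
smooth. When any two variables are set to zero the equation stays non-zero.
Thus the complement of $Y$ has codimension two, and the irreducible
hypersurface $\Spec P$ is normal by Serre's criterion.

\begin{prop}\label{Z}
There is an isomorphism $\cZ\simeq Y\times B\ga$ under which the morphism
$\cZ\to\cJ$ is the projection to the fibre $B\ga$ at $\tau=0$.
\end{prop}

{\it Proof:} Consider a family in $\cZ$. The condition $\phi_ow_o=0$ means
that $\tau=0$. Hence the kernel and the image of $\phi_o$ are the same line
subbundle. The same holds for its conjugates $\phi_i$, and that subbundle is
spanned by $w_i$. Choose locally $w_i'$ with $\phi_iw_i'=w_i$. These choices
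form a torsor under $U=\ga^{11}$.

The choice identifies each $E_i$ with $\OO[\eps]/(\eps^2)$, so that $w_i'=1$,
$w_i=\eps$, and $\phi_i$ is multiplication by $\eps$. We have $b(1)=1$ and
$b(\eps)=0$. The edge $v_{a,j}$ becomes multiplication by an element
$x_{a,j}+y_{a,j}\eps$. Conversely, such data give a family in $\cZ$ provided
that at most one $x_{a,j}$ vanishes at each point. Let $T\subset{\mathbb
A}^{24}$ be the open set defined by this condition. We have shown that
$\cZ=[T/U]$. The group $U$ fixes the $x_{a,j}$ and acts by
$$y_{a,j}\mapsto y_{a,j}+(t_{head}-t_{tail})\,x_{a,j},$$
where the subscripts denote the ends of the edge. This is an action of the
type introduced by Nagata \cite{na}. Write $U=\ga\times U'$, where $\ga$ is
the diagonal, which acts trivially, and $U'=\{t_o=0\}$. The morphism to $\cJ$
is induced by $t_o:U\to\ga$. It remains to show that $[T/U']\simeq Y$.

Put $m_a+m_a'\eps:=\prod_{j=1}^4(x_{a,j}+y_{a,j}\eps)$. Under $U$ the function
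$m_a$ is invariant, and $m_a'$ changes by $(t_{o'}-t_o)m_a$. So the functions
$$x_{1,5}:=m_2m_3'-m_3m_2',\quad x_{2,5}:=m_3m_1'-m_1m_3',\quad
x_{3,5}:=m_1m_2'-m_2m_1'$$
are invariant. They satisfy $\sum_am_ax_{a,5}=0$, which is the equation
(\ref{P}). We get a $U'$-invariant map $T\to Y$, and we claim that it is a
torsor.

By cyclic symmetry it suffices to work over the open set where the
coordinates $x$ of all edges except $(1,j)$ are invertible. The edges other
than $(1,j)$ and $(2,1)$ form a spanning tree. There is a unique element of
$U'$, depending regularly on the point, which makes $y=0$ on this tree. On the
resulting slice $m_3'=0$, and
$$x_{1,5}=(\mbox{unit})\cdot y_{2,1},\qquad
x_{2,5}=(\mbox{unit})\cdot y_{1,j},$$
where the units are monomials, up to sign, in the invertible coordinates. On
the corresponding open subset of $Y$ the equation just expresses $x_{3,5}$ in
terms of the other variables. So the slice maps isomorphically onto this open
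subset. \qed

\subsection{Vanishing outside the stratum}

\begin{lemma}\label{vanish}
The class $\xi^{16}\in H^{32}(\cY,\OO)$ vanishes on $\cY\setminus\cZ$.
\end{lemma}

{\it Proof:} The null endomorphisms form the kernel of a map of vector bundles
on $\cY$. Let $\cY_1$ be the open substack where this map is injective on
fibres. Every automorphism of a family has the form $1+\phi$ with $\phi$ a
null endomorphism, so families in $\cY_1$ have no non-trivial automorphisms.
Hence $\cY_1$ is a quasi-separated algebraic space of finite type, of
dimension at most $28$. On such a space the cohomology of quasi-coherent
sheaves vanishes above the dimension (\cite{st}, Cohomology of Algebraic
Spaces, section ``Vanishing above the dimension''). Thus $\xi^{15}=0$ on
$\cY_1$. On the open substack $\cY_2=\{\tau\ne0\}$ we have $\xi=0$ by Lemma
\ref{xi}.

Take a point outside $\cY_1\cup\cY_2$. It has a null endomorphism $\phi\ne0$,
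and $\phi_o\ne0$ because all the $\phi_i$ are conjugate. Since $\tau=0$, the
conditions $\phi_ow_o=0$ and $b\phi_o=0$ make $\phi_o$ a multiple of
$w_o\otimes b$. So the point lies in $\cZ$, and
$\cY\setminus\cZ=\cY_1\cup\cY_2$.

On this union the classes $\xi^{15}$ and $\xi$ come from cohomology with
supports in two disjoint closed subsets. Therefore their product is zero. \qed

\begin{prop}\label{unbounded}
The stack $[V/H]$ is not $F$-bounded in degree $32$.
\end{prop}

{\it Proof:} Otherwise $\cY$ would be $F$-bounded in degree $32$, by Lemma
\ref{pass}. The ring $P$ is $F$-split (see \ref{split}). By Lemmas \ref{xi}
and \ref{vanish} and Proposition \ref{Z}, the class $\beta=\xi^{16}$ satisfies
the assumptions of Proposition \ref{stratum}. The conclusion of that
proposition contradicts Proposition \ref{wild} in the Appendix. \qed

\section{Quotients by reductive groups}

\subsection{Matrix invariants}

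Here we prove Theorem \ref{main}. Put $\cX=[\Mat_n^{\oplus N}/PGL_n]$. The
irreducible $N$-tuples form a $PGL_n$-torsor over an open subscheme
$X\subset\Spec R_{n,N}$ (see \cite{ar}). Thus $X$ is also an open substack of
$\cX$. The tuples which preserve some subspace of dimension $d$, $0<d<n$, have
codimension at least
$$Nd(n-d)-\dim Gr(d,n)\ge(N-1)(n-1)\ge34 .$$
Suppose that $R_{n,N}$ has FFRT. Then so does $X$, and $\cX$ is $F$-bounded in
degree $32$ by Proposition \ref{large}.

We pass to the quiver by the device used for local quivers in \cite{lp}.
Write
$$\kk^n=\kk\oplus(\kk^2)^{\oplus11}\oplus\kk^{n-23}.$$
Let $G\subset PGL_n$ be the image of the block diagonal subgroup. Normalizing
the first block to be $1$, we have $G=H\times GL_{n-23}$. Let $D$ be the
variety of block diagonal matrices in which different blocks have no common
eigenvalue, and put
$$\cX':=[(D\times\Mat_n^{\oplus(N-1)})/G].$$
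For $A\in D$ the operator $[A,-]$ is invertible on the off-diagonal blocks.
Hence $PGL_n\times^GD\to\Mat_n$ is \'etale, and $\cX'\to\cX$ is representable
and \'etale.

The arrows of our quiver correspond to distinct off-diagonal blocks, so $V$ is
a direct summand of the $G$-module $\Mat_n$. Projection of the second matrix
to $V$, together with $G\to H$, gives a morphism $\cX'\to[V/H]$. Choose
$A_0\in D$ with scalar blocks. The map $v\mapsto(A_0,v,0,\dots,0)$, together
with $H\subset G$, gives a section of this morphism.

Applying both parts of Lemma \ref{pass}, we find that $[V/H]$ is $F$-bounded
in degree $32$. This contradicts Proposition \ref{unbounded}, and Theorem
\ref{main} is proved.

\subsection{Projective quotients}

Let $Q$ be the quiver with vertices $1,\dots,13$ and with $45$ arrows from $i$
to $j$ for each $i<j$. Take the dimension vector $d=(1,2,\dots,2,1)$. Choose
integers $\lambda_1>\dots>\lambda_{13}$ such that $\lambda\cdot d=0$ and
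$\lambda\cdot d'\ne0$ for all dimension vectors $0<d'<d$. This is possible
because $d$ is primitive. A representation is {\em stable} if
$\lambda\cdot d'<0$ for the dimension vector $d'$ of every proper non-zero
subrepresentation. By King's construction \cite{ki}, the stable
representations have a smooth projective fine moduli space $X$.

\begin{thm}
In every positive characteristic, the bundles $F^e_*\OO_X$, $e\ge0$, have
infinitely many non-isomorphic indecomposable summands.
\end{thm}

{\it Proof:} Let $\cX$ be the quotient stack of the space of all
representations by $(\prod_iGL_{d_i})/{\bf G}_m$. It contains $X$ as an open
substack. Let $0<d'<d$ and put $\delta=\sum_{i<j}d'_i(d_j-d'_j)$. If
$\delta=0$, then $d'_j=d_j$ for all $j$ beyond the first non-zero entry of
$d'$. In that case $\lambda\cdot d'<0$, because $\lambda$ is decreasing. Hence
a destabilizing $d'$ has $\delta\ge1$. The graded subspaces of dimension $d'$
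form a variety of dimension at most $11$, and to preserve one of them is
$45\delta$ independent conditions. So the complement of $X$ has codimension at
least $34$. If $X$ had FFRT, then $\cX$ would be $F$-bounded in degree $32$.

Now split the vertex $*$ of \ref{quiver} into a source, from which the arrows
$w_i$ start, and a sink, at which the arrow $b$ ends. Add an arrow from the
source to the sink. The result has no oriented cycles and is a subquiver of
$Q$ with the same vertices. Its stack of representations is therefore a
retract of $\cX$. The open substack where the added arrow is invertible is
$[V/H]$. Again Lemma \ref{pass} leads to a contradiction with Proposition
\ref{unbounded}. \qed

\subsection{Remarks and questions}

If the group is linearly reductive, then the sheaves $\HH^i_e$ vanish for
$i>0$ and the obstruction is absent, in agreement with \cite{sv}. For $SL_2$
acting on several copies of the plane, the vectors fixed by $\ga$ form an
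affine space on which its normalizer acts through a torus. This agrees with
the positive result of \cite{rsv2}. In our example the normalizer acts on the
fixed vectors through a large unipotent group, and this is how the ring $P$
appears.

We have not tried to make the numbers $23$ and $34$ as small as possible.

\begin{quess}
What is the least $n$ for which $R_{n,N}$ fails to have FFRT when $N$ is
large? Which connected reductive groups have FFRT invariants for all
representations whose symmetric algebra has a good filtration?
\end{quess}

The property FFRT was introduced as a route to the simplicity of rings of
differential operators. Theorem \ref{main} closes this route for matrix
invariants, but does not decide the simplicity itself.

\begin{ques}
Is the ring of differential operators on $R_{n,N}$ simple in positive
characteristic?
\end{ques}

\appendix

\section{The trinomial hypersurface}

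In this Appendix $P$ is the ring (\ref{P}). Our argument is close to the
approach of Hara and Ohkawa \cite{ho}, who study FFRT through vector bundles
on orbifold curves. Differential operators were used as an obstruction to
FFRT by Mallory \cite{ma}.

\subsection{Splitting and grading}\label{split}

The polynomial $(u_1+u_2+u_3)^{p-1}$ contains the monomial $u_1^{p-1}$, in
which all exponents are less than $p$. By Fedder's criterion \cite{fe} the
graded ring $P$ is $F$-split.

The ring $P$ is graded by the quotient $\Lambda\simeq\Z^{13}$ of $\Z^{15}$ in
which the degrees of $u_1,u_2,u_3$ are identified. It is a free module over
$\kk[u_1,u_2]$, with a basis formed by the monomials not divisible by any
$u_a$. Let $\PP^1=\operatorname{Proj}\kk[u_1,u_2]$, let $K$ be its function
field, and let $z_a\in\PP^1$ be the point $u_a=0$. From this basis we see that
the component of $P$ whose degree is the class of $c\in\Z^{15}$ is
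\begin{equation}\label{comp}
P_{[c]}=H^0\Bigl(\PP^1,\OO\bigl({\textstyle\sum_a}(\min_jc_{a,j})\,z_a\bigr)
\Bigr)\cdot x^c\ \subset\ K\cdot x^c .
\end{equation}

\subsection{Summands of large rank}

Fix $q=p^e$ and choose $\nu\in\{4,5\}$ prime to $p$. Choose integers
$h_1=0,h_2,\dots,h_5$ such that
$$\nu h_j\equiv1-j\pmod q,$$
and define $h\in\Z^{15}$ by $h_{a,j}=h_j$. The sum
$$M:=\bigoplus_{\delta\in\Lambda}P_{[h]+q\delta}$$
is a direct summand of the $P$-module $F^e_*P$, and is graded by $\delta$.
After inverting all non-zero homogeneous elements of $P$, its components
become the spaces $K\cdot x^{h+qc}$. Hence $M$ has rank $[K:K^q]=q$.

\begin{lemma}\label{brick}
Every endomorphism of $M$ of degree zero is a scalar.
\end{lemma}

{\it Proof:} After the above localization such an endomorphism has the form
$fx^{h+qc}\mapsto D(f)x^{h+qc}$, where $D:K\to K$ is $K^q$-linear.

{\it Step 1:} Given indices $j_1,j_2,j_3$ and integers $n_1,n_2,n_3$, take
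$c_{a,j_a}=n_a$ and all other entries of $c$ very large. By (\ref{comp}) the
map $D$ preserves the global sections of $\OO(\sum_a(h_{j_a}+qn_a)z_a)$. These
are the global sections of the bundle
$$F^e_*\OO\bigl({\textstyle\sum_a}h_{j_a}z_a\bigr)\otimes
\OO\bigl({\textstyle\sum_a}n_az_a\bigr),$$
and they generate it when the $n_a$ are large. So $D$ preserves each of the
sheaves $\OO(\sum_ah_{j_a}z_a)$.

For $j_1=j_2=j_3=1$ this says that $D$ is an endomorphism of
$F^e_*\OO_{\PP^1}$. Thus $D$ is a global differential operator on $\PP^1$, in
the sense of Grothendieck. Let $r$ be its order. Its principal symbol is a
non-zero section of $T_{\PP^1}^{\otimes r}$, and has $2r$ zeros.

{\it Step 2:} We show that the symbol vanishes to order at least $3r/4$ at
each $z_a$. Let $z$ be a local coordinate at $z_a$. Write
$D=\sum_{i\le r}g_i(z)\partial^{[i]}$, where
$\partial^{[i]}z^m={m\choose i}z^{m-i}$. The symbol is given by $g_r$; let
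$r-l$ be its order of vanishing. We may assume that $l>0$.

For $m\in\Z$ let $\psi(m)\in\kk$ be the coefficient of $z^{m-l}$ in $D(z^m)$.
The function $\psi$ has period $q$, since $D$ commutes with $z^q$. It is a
linear combination of the functions ${m\choose i}$, $i\le r$, in which
${m\choose r}$ has a non-zero coefficient. Hence $\psi\ne0$ and
$(S-1)^{r+1}\psi=0$, where $S$ is the shift $m\mapsto m+1$. By Step 1 the
operator $D$ preserves $z^{-h_j}\kk[[z]]$ for every $j$. Therefore
$$\psi(-h_j+i)=0\qquad\mbox{for }0\le i<l .$$

Choose $\nu'>0$ with $\nu\nu'\equiv1\pmod q$, and put $\chi(m)=\psi(\nu'm)$.
Then $\chi\ne0$. Also $(S-1)^{r+1}\chi=0$, because $S-1$ divides $S^{\nu'}-1$.
The function $\chi$ vanishes at the points
$$\nu(-h_j+i)\equiv j-1+\nu i\pmod q,\qquad1\le j\le\nu,\quad0\le i<l,$$
that is, at $0,1,\dots,\nu l-1$. A non-zero solution of $(S-1)^{r+1}\chi=0$
cannot vanish at $r+1$ consecutive integers. So $\nu l\le r$, and
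$r-l\ge3r/4$.

{\it Step 3:} Summing over the three points we get $9r/4\le2r$. Thus $r=0$,
and $D$ is multiplication by a global function on $\PP^1$. \qed

\begin{prop}\label{wild}
There is no finitely generated $P$-module $L$ such that every $F^e_*P$ is a
direct summand of a finite sum of copies of $L$.
\end{prop}

{\it Proof:} Let ${\mathfrak m}\subset P$ be the ideal generated by the
variables. We first check that the ${\mathfrak m}$-adic completion
$\widehat M$ is indecomposable. The algebra
$B=\End_P(M)/{\mathfrak m}\End_P(M)$ is finite-dimensional and
$\Lambda$-graded, and $B_0=\kk$ by Lemma \ref{brick}. Since $\Lambda$ is
torsion free, the homogeneous elements of non-zero degree are nilpotent. A
product of such elements of opposite degrees is a non-invertible scalar, hence
zero. So they span an ideal of codimension one. An ideal of a
finite-dimensional algebra which is spanned by nilpotent elements is
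nilpotent, by Wedderburn's theorem. Thus $B$ is local, and so is the
endomorphism ring of $\widehat M$.

If $L$ existed, then by the Krull--Schmidt theorem over $\widehat P$ the
module $\widehat M$ would be a direct summand of $\widehat L$, for every $e$.
But $M$ has rank $p^e$, so $\widehat M$ needs at least $p^e$ generators. \qed

\end{document}
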